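# Physical measures of analytic partially hyperbolic surface endomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every real-analytic partially hyperbolic endomorphism of $\mathbb T^2$ whose linearisation has irrational eigenvalues has exactly one physical measure, and that its basin has full area. In the other homotopy classes, finitely many physical measures describe almost every orbit unless some unstable curve is closed. No genericity is assumed, and the centre exponent may have any sign. Both results rest on a classification of the $u$-Gibbs measures with non-negative centre exponent.

**Keywords:** Partial hyperbolicity, Non-invertible dynamics, Physical measures, Measure rigidity.

**MSC 2020:** 37C40, 37D30, 37A35.

## 1. Introduction

The topological structure of partially hyperbolic endomorphisms of the torus is now well understood, and it is largely governed by the homotopy class. Less is known about the statistics of their orbits, where the general theorems either concern generic maps or assume a sign for the centre exponent. In this paper, we show that for real-analytic maps the homotopy class also governs the statistics. We also show that closed unstable curves are the only obstruction to a finite statistical description.

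We first fix the definitions. A local diffeomorphism $f:\mathbb T^2\to\mathbb T^2$ is a *partially hyperbolic endomorphism* if there is a continuous family of closed cones $\mathcal C$ which $Df$ maps into its own interior and whose vectors are uniformly expanded. Such a map has a continuous invariant centre direction $E^c$ transverse to $\mathcal C$. The *linearisation* $A$ is the matrix by which $f$ acts on $\pi_1(\mathbb T^2)=\mathbb Z^2$.

Hall and Hammerlindl proved that $f$ is dynamically coherent and leaf conjugate to $A$ when $A$ is hyperbolic, that is, when its eigenvalues satisfy $|\lambda_1|<1<|\lambda_2|$ [HH18]. They later treated every homotopy class [HH20]. We call $A$ *irrational* if no power of $A$ has an integer eigenvalue. Every hyperbolic linearisation is irrational. By [HH20], a linearisation is irrational as soon as it has no integer eigenvalue itself.

The *basin* of an invariant probability measure $\mu$ is the set of $x$ for which $\frac1n\sum_{k<n}\delta_{f^kx}\to\mu$. The measure is *physical* if its basin has positive area. Palis proposed that a typical system should have finitely many physical measures whose basins cover almost every point [Pal00]. Tsujii proved this for $C^r$-generic partially hyperbolic surface endomorphisms with $r\ge19$ [Tsu05]. His theorem does not decide the question for a given map, and does not count the measures.

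Each backward orbit of $f$ determines an *unstable curve* tangent to $\mathcal C$. An invariant measure is *$u$-Gibbs* if its lift to the space of backward orbits is absolutely continuous along these curves. Every physical measure is $u$-Gibbs.

**Theorem A.** *Let $f:\mathbb T^2\to\mathbb T^2$ be a real-analytic partially hyperbolic endomorphism with irrational linearisation. Then $f$ has exactly one $u$-Gibbs measure. Its basin has full length in every $C^2$ curve tangent to $\mathcal C$. In particular, it is the only physical measure and its basin has full area.*

**Theorem B.** *Let $f:\mathbb T^2\to\mathbb T^2$ be a real-analytic partially hyperbolic endomorphism with no closed unstable curve. Then $f$ has finitely many ergodic $u$-Gibbs measures. They are physical, their supports are disjoint, and the union of their basins has full area.*

Neither the hypothesis on $A$ nor that on closed curves can be dropped. A partially hyperbolic linear map with integer eigenvalues has infinitely many ergodic $u$-Gibbs measures, and $(x,y)\mapsto(2x,y)$ has no physical measure.

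Both theorems depend on the following rigidity statement. We write $\chi^u>\chi^c$ for the Lyapunov exponents of an ergodic measure.

**Theorem C.** *Let $f:\mathbb T^2\to\mathbb T^2$ be a real-analytic partially hyperbolic endomorphism, and let $\mu$ be an ergodic $u$-Gibbs measure with $\chi^c\ge0$. Then either $\mu$ is absolutely continuous, or $\mu$-almost every unstable curve is closed and $A$ is not irrational.*

The closest earlier result is due to Cantarino and Santiago [CS24]. They treat strongly transitive $C^2$ maps whose unstable direction depends on the backward orbit, and measures with full support and $\chi^c>0$. They deduce uniqueness for those perturbations of irreducible linear expanding maps with simple spectrum for which this dependence holds. Related theorems for invertible systems appear in [Kat23, ALOS22]. Theorem C needs more regularity, but it makes no assumption of transitivity, full support or non-integrability. It also covers zero exponents, which is essential for Theorems A and B.

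After the preliminaries of Section 2, we show in Section 3 that $\mu$ is absolutely continuous unless a typical point determines its unstable curve. The tool is the converse of Pansu's theorem [DMMPR25], applied to jets of curves. In Sections 4 and 5 we classify the remaining measures, using entropy and the arithmetic of $A$. In Section 6 we show that measures with zero exponent are isolated, by a smoothing argument built on Tsujii's transversality method. Theorems A and B are proved in Section 7.

Analyticity is used only to know that unstable curves with contact of infinite order coincide. The theorems therefore hold for every $C^\infty$ map with this property. We do not know whether they hold for all $C^\infty$ maps.

## 2. Unstable curves

In this section we set up notation and collect three lemmas. The positive constants $C$ and $c$ may change from line to line, and $a\asymp b$ means $C^{-1}\le a/b\le C$.

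Let $d=|\det A|$ and $J_n(x)=\|D_xf^n|_{E^c}\|$. The cone condition gives $\kappa\in(0,1)$ such that, for unit vectors $v\in\mathcal C(x)$,
$$
\begin{gathered}
\|D_xf^nv\|\asymp\|D_xf^n\|\ge C^{-1}e^{cn},\qquad |\det D_xf^n|\asymp J_n(x)\|D_xf^n\|,\\
J_n(x)\le C\|D_xf^n\|^{1-\kappa}.
\end{gathered}\tag{2.1}
$$
In particular, $\|(D_xf^n)^{-1}\|\asymp1/J_n(x)$.

The map $f$ induces a $d$-fold covering $f_P$ of $P=\mathbb T^2\times\mathbb{RP}^1$. On $P$, define
$$\psi^u(x,s)=\log\|D_xf|_s\|,\qquad \psi^c=\log|\det Df|-\psi^u .$$
For $s\subset\mathcal C(x)$, the Birkhoff sums $S_n\psi^u$ and $S_n\psi^c$ equal $\log\|D_xf^n\|$ and $\log J_n(x)$ up to a bounded error. A point on a curve is regarded as a point of $P$ by means of its tangent line.

Let $\tilde f$ be a lift of $f$ to $\mathbb R^2$, and let $K=\varprojlim\mathbb Z^2/A^k\mathbb Z^2$. This is a compact abelian group on which $A$ acts injectively. The space of backward orbits is
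$$X=(\mathbb R^2\times K)/\sim,\qquad [x+n,\omega]=[x,\omega+n]\quad(n\in\mathbb Z^2).$$
The point $\hat x=[x,\omega]$ represents the orbit $x_{-k}=\tilde f^{-k}(x+\omega_k)\bmod\mathbb Z^2$, where $\omega_k\in\mathbb Z^2$ represents $\omega$ modulo $A^kK$. The map $f$ lifts to the homeomorphism $F[x,\omega]=[\tilde fx,A\omega]$. The group $K$ acts by $\hat x+v=[x,\omega+v]$, and its orbits are the fibres of the projection $p(\hat x)=x_0$.

On each *sheet* $\mathbb R^2\times\{\omega\}$, the images of $\mathcal C$ along backward orbits shrink to a line field $E^u(\cdot,\omega)$. This is tangent to a foliation $\mathcal F^u_\omega$ of the plane by properly embedded lines. We call these lines *leaves* in $X$, and *unstable curves* in $\mathbb R^2$ or $\mathbb T^2$. Let $\Gamma(\hat x)$ be the unstable curve of $\hat x=[x,\omega]$, translated by $-x$. It depends continuously on $\hat x$.

We use two standard consequences of the graph transform [HPS77]. First, $E^u(\cdot,\omega)$ is uniformly Lipschitz. Indeed, $f^n$ contracts directions in $\mathcal C$ by $J_n/\|Df^n\|$, which is exponentially smaller than the least factor by which it stretches a vector. Second, unstable curves are real-analytic, since the transform preserves graphs that extend holomorphically to a fixed small disc with slope in the complexified cone.

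Fix a large constant $D$. A curve is *admissible* if it is tangent to $\mathcal C$ and has curvature at most $D$. A *standard pair* is a probability measure on an admissible arc of length in $[1,2]$ whose density has $D$-Lipschitz logarithm. Curvature and distortion stay bounded under iteration, and every sufficiently high iterate of a standard pair is a convex combination of standard pairs.

We identify an $f$-invariant measure with its lift to $X$. A *$u$-set* is a non-empty compact $F$-invariant union of leaves. The following facts are classical; see [PS82], [Dol04] and [BDV05, Chapter 11].

- The $u$-Gibbs measures on a $u$-set $Y$ form a non-empty compact convex set $\mathcal G(Y)$. Almost every ergodic component of a $u$-Gibbs measure is $u$-Gibbs.
- A $u$-Gibbs measure is an average of standard pairs on leaves. Its conditional measures on plaques are equivalent to length, and its support is a $u$-set.
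- If $\ell_n$ are standard pairs placed in sheets, every limit of $\frac1n\sum_{k<n}F^k_*\ell_n$ is $u$-Gibbs.

**Lemma 2.1.** *If $\mu$ is $u$-Gibbs, then $\mu$-almost every $\hat x$ is a limit of points of its own leaf which tend to infinity along the leaf.*

*Proof.* Otherwise some set $E$ of positive measure meets each leaf in a set of uniformly bounded leaf diameter. Then $F^{-n}E$ meets each leaf in a set of exponentially small diameter. So $\mu(F^{-n}E)\to0$, contradicting invariance. ∎

Next is a standard large deviation estimate; compare [Dol04].

**Lemma 2.2.** *Let $Y$ be a $u$-set and $\mathcal U$ a neighbourhood of $\mathcal G(Y)$. For every standard pair $\ell$ on a leaf of $Y$,*
$$\ell\Big\{\hat x:\tfrac1m\textstyle\sum_{k<m}\delta_{F^k\hat x}\notin\mathcal U\Big\}\le Ce^{-cm}.$$
*When $Y=X$, this holds for every standard pair in a sheet.*

*Proof.* By convexity and compactness, it suffices to bound $\ell\{S_m\varphi\ge0\}$ when $\varphi$ is continuous, Lipschitz on sheets, and has negative integral for every measure in $\mathcal G(Y)$. For large $N$, the last fact above gives $\ell(S_N\varphi)\le-cN$ for all $\ell$.

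Cut $F^N_*\ell$ into standard pairs. On the preimage of each, replace $S_N\varphi$ by its supremum, and call the resulting function $S^+$. The change is bounded independently of $N$. Fix $N$ with $\ell(S^+)\le-2$, and then $t>0$ with $\ell(e^{tS^+})\le1-t$, for all $\ell$. By induction $\ell(e^{tS_{jN}\varphi})\le(1-t)^j$. Markov's inequality finishes the proof. ∎

Hence, for almost every point of any $C^2$ curve tangent to $\mathcal C$, all limits of the empirical measures are $u$-Gibbs.

As in [HH18], fix a smooth foliation $\mathcal F$ of $\mathbb T^2$ whose tangent field is close to $E^c$, and let $\mathcal F_n=f^{-n}\mathcal F$. These foliations are uniformly transverse to $\mathcal C$.

**Lemma 2.3.** *Let $x\in\gamma$ and $x'\in\gamma'$ be points of admissible curves, joined by an arc of $\mathcal F_n$ of length $s$. Let $\alpha$ be the angle between the curves at these points. Suppose that $sJ_k(x)\le\varrho$ for $0\le k\le n$, where $n\varrho$ is sufficiently small. Then:*

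1. *$\operatorname{dist}(f^kx,f^kx')\le C\varrho$ for $k\le n$;*
2. *up to time $n$, the Birkhoff sums at $x$ and $x'$ of a Lipschitz function on $P$ differ by $O(\alpha+n\varrho)$;*
3. *the $\mathcal F_n$-holonomy from $\gamma$ to $\gamma'$ has derivative $e^{O(\alpha+n\varrho)}$ at $x$.*

*Proof.* Directions in $\mathcal C$ are contracted exponentially. So, while two orbits stay $C\varrho$-close, the angle at time $k$ is $O(e^{-ck}\alpha+\varrho)$, and (2) holds. In particular, $J_k$ is comparable to $J_k(x)$ along the arc. Since $Df^k$ stretches vectors tangent to $\mathcal F_n$ by a factor comparable to $J_k$, claim (1) follows by induction.

The holonomy is conjugated by $f^n$ to a holonomy of the fixed smooth foliation $\mathcal F$. Claim (3) therefore follows from (2) applied to $\psi^u$. ∎

## 3. Absolute continuity

Call an ergodic $u$-Gibbs measure *laminar* if, on a set of full measure, $\Gamma(\hat x)$ depends only on $x_0$. In this section we prove Theorem C for measures which are not laminar.

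The space $\mathbb R^{k+2}$ of $k$-jets $(t,y_0,\dots,y_k)$ of real functions is a Carnot group whose Haar measure is Lebesgue measure. Its horizontal layer is spanned by
$$\xi_1=\partial_t+\sum_{j<k}y_{j+1}\partial_{y_j},\qquad \xi_2=\partial_{y_k}.$$

**Theorem 3.1** (De Philippis, Marchese, Merlo, Pinamonti and Rindler). *Let $I_1,I_2$ be disjoint compact intervals. For $i=1,2$, let $\nu_i$ be a finite measure on $\mathbb R^{k+2}$ which is an integral of measures absolutely continuous with respect to length on smooth horizontal curves. Suppose that at almost every point of these measures, the curve is tangent to $\xi_1+a\xi_2$ for some $a\in I_i$. Then $\min(\nu_1,\nu_2)$ is absolutely continuous.*

This is the following special case of [DMMPR25]. The decomposability bundle of $\min(\nu_1,\nu_2)$ contains two independent horizontal directions, so it is the whole group. By Theorem 1.2 there, every Lipschitz function is Pansu differentiable almost everywhere for this measure. By Theorem 1.1 there, the measure is then absolutely continuous. The planar case $k=0$ goes back to [ACP05]; see also [DR16].

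**Proposition 3.2.** *If an ergodic $u$-Gibbs measure $\mu$ is not laminar, then it is absolutely continuous, and $E^u(\hat x)$ is not almost surely a function of $x_0$.*

*Proof.* Cover $\mathbb T^2$ by small boxes with linear coordinates in which unstable curves are graphs $y=g(t)$. By analyticity, $\Gamma(\hat x)$ is determined by the derivatives of $g$ at $x_0$. So, in some box, there is a least $k\ge0$ such that $g^{(k+1)}$ is not almost surely a function of $x_0$.

Choose disjoint compact intervals $I_1,I_2$ which are both charged by the conditional law of $g^{(k+1)}$ given $x_0$, for a set of $x_0$ of positive measure. Restrict $\mu$ to the set where $g^{(k+1)}\in I_i$, and let $\nu_i$ be its image under the $k$-jet map. The $k$-jet is a function of $x_0$. Hence $\min(\nu_1,\nu_2)$ is non-zero and is carried by a graph over the $(t,y_0)$-plane.

The $k$-jet of $g$ traces out a curve tangent to $\xi_1+g^{(k+1)}\xi_2$, so Theorem 3.1 applies. A graph over the plane is a null set when $k\ge1$. Thus $k=0$, and $\mu$ has a non-zero absolutely continuous part. This part is invariant, so it equals $\mu$. ∎

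## 4. Laminar measures

In this section and the next, we prove the following.

**Proposition 4.1.** *Let $\mu$ be laminar with $\chi^c\ge0$. Then either*

- *(i) almost every unstable curve is closed and $A$ is not irrational, or*
- *(ii) $f$ is expanding and $\mu$ is absolutely continuous.*

We may replace $f$ by an iterate and $\mu$ by one of its finitely many ergodic components. We therefore assume that every line periodic under $A$ is fixed, and that the real eigenvalues of $A$ are positive.

Let $\mathcal E$ be the $F$-invariant $\sigma$-algebra of measurable unions of leaves. Write $H$ for conditional Shannon entropy and $h(F\mid\mathcal E)$ for the entropy of $\mu$ relative to $\mathcal E$. Set
$$h=H(x_{-1}\mid x_0,\mathcal E).$$
By invariance, $H(x_{-n}\mid x_0,\mathcal E)=nh$. Our first aim is to show that $h>0$.

**Lemma 4.2.** *Let $g$ be a continuous map from $X$ to a circle or torus. Suppose that $g(F^{-k}\hat x)$ and $g(F^{-k}\hat y)$ approach each other exponentially whenever $\hat x$ and $\hat y$ lie on one leaf. If the factor generated by $g$ has zero entropy relative to $\mathcal E$, then $g$ is constant on almost every leaf.*

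*Proof.* Let $Q$ be a randomly translated grid in the target. By Borel–Cantelli, typical points of one leaf have the same $Q$-itinerary at all sufficiently negative times. Zero relative entropy implies that, for every $N$, the cell $Q(g\hat x)$ is determined by $\mathcal E$ and the itinerary before time $-N$. So it is the same for typical points of a leaf. Now refine the grid and use continuity. ∎

The next lemma is a relative form of the folding entropy inequality of [Liu03].

**Lemma 4.3.** *We have $0<h(F\mid\mathcal E)\le h$. In particular, $d\ge2$.*

*Proof.* Lemma 4.2 with $g=p$ gives positivity.

Fix $n$. Let $Q_r$ be the dyadic grid of mesh $r$, and let $R$ be a finite partition fine enough to separate the inverse branches of $f^n$. Then
$$h(F^n,Q_r\mid\mathcal E)\le H\big(R(x_{-n})\mid Q_r(x_0),\mathcal E\big)+H\big(Q_r(x_{-n})\mid R(x_{-n}),Q_r(x_0)\big).$$
As $r\to0$, the left side tends to $nh(F\mid\mathcal E)$ and the first term on the right tends to $nh$.

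For small $r$, (2.1) shows that the image of a cell under an inverse branch meets at most $C(1+1/J_n(x_{-n}))$ cells. So the last term is at most $C+\int\log^+(1/J_n)\,d\mu$. This is $o(n)$ because $\chi^c\ge0$. ∎

Let $m_{\hat x}$ be the conditional measure of $\mu$ given $x_0$ and $\mathcal E$. Laminarity forces this measure to live on a coset of a group. The argument is in the spirit of the high entropy method [EK03].

**Lemma 4.4.** *There is an $\mathcal E$-measurable family of closed subgroups $V(\hat x)\subset K$ such that, almost surely,*

1. *$\Gamma(\hat x+v)=\Gamma(\hat x)$ for all $v\in V(\hat x)$;*
2. *$m_{\hat x}$ is carried by $\hat x+V(\hat x)$;*
3. *$V(F\hat x)\cap AK=AV(\hat x)$.*

*Proof.* Let $S(\hat x)$ be the set of $v\in K$ such that $\hat x+v$ lies in the support of the conditional measure of $\mu$ given $x_0$ alone. Almost surely,
$$0\in S(\hat x),\qquad S(\hat x+v)=S(\hat x)-v,\qquad S(F\hat x)\cap AK=AS(\hat x).\tag{4.1}$$
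By laminarity and continuity, $\Gamma$ is constant on $\hat x+S(\hat x)$.

We claim that $S$ is $\mathcal E$-measurable. Over a small disc $U$, write points of $X$ as $(x,\omega)\in U\times K$, and let $\gamma\subset U$ denote the unstable plaque. The joint law of $(\gamma,x,\omega)$ is equivalent to a measure of the form
$$\Pi(d\gamma)\,\operatorname{length}_\gamma(dx)\,\Pi_\gamma(d\omega).$$
Since $\gamma$ is a function of $x$, the law of $\omega$ given $x$ is equivalent to $\Pi_\gamma$. Thus $S(x,\omega)=\operatorname{supp}\Pi_\gamma-\omega$ is essentially constant along almost every plaque, which proves the claim.

Now define
$$V(\hat x)=\{v\in K:\ S(F^n\hat x)+A^nv=S(F^n\hat x)\text{ for all }n\ge0\}.$$
Then $V\subset S$, which gives (1). The last identity of (4.1) gives (3). If $\hat x+v$ is typical for $m_{\hat x}$, then each of the $\mathcal E$-measurable functions $S\circ F^n$ takes the same value at $\hat x$ and $\hat x+v$. The middle identity of (4.1) gives (2). ∎

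We show next that $V(\hat x)$ is very well approximated by short integer vectors. Let $\tilde x_{-k}\in[0,1)^2$ be the lift of $x_{-k}$, and define digits $e_k=\tilde f(\tilde x_{-k})-\tilde x_{-k+1}\in\mathbb Z^2$. They form a stationary process with finitely many values, and
$$\hat x=\Big[\tilde x_0,\ \sum_{k\ge1}A^{k-1}e_k\Big].$$
We write $e_{(n,N]}$ for the block of digits with $n<k\le N$. Fix $B\ge\log\|A\|$ such that $|\sum_{k\le n}A^{k-1}(e_k'-e_k)|\le e^{Bn}$ for any two digit sequences.

**Lemma 4.5.** *Let $W(\hat x)$ be closed subgroups of $K$ such that $m_{\hat x}$ is carried by $\hat x+W(\hat x)$, and let $M\ge2$ be an integer. For almost every $\hat x$ and all large $n$, there is a non-zero vector $v_n\in\mathbb Z^2$ with*
$$|v_n|\le e^{Bn}\qquad\text{and}\qquad v_n\in W(\hat x)+A^{Mn}K .$$

*Proof.* Put $N=Mn$. By the chain rule and the ergodic theorem,
$$m_{\hat x}(\hat x+A^NK)=e^{-Nh+o(N)}.\tag{4.2}$$

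Fix $\varepsilon>0$. The relative Shannon–McMillan–Breiman theorem and Lemma 4.3 give $j_0$ and a set of positive measure on which, for all $j\ge j_0$, the block $e_{(0,j]}$ has probability at least $e^{-j(h+\varepsilon)}$ given $\mathcal E$. For large $n$, the backward orbit of $\hat x$ visits this set at some time between $(1-\varepsilon)n$ and $n$. So the block $e_{(n,N]}$ of $\hat x$ has probability at least $e^{-(N-(1-\varepsilon)n)(h+\varepsilon)}$ given $\mathcal E$.

Conditioning further on $x_0$ reduces this probability by more than a factor $N^2$ only on a set of measure at most $N^{-2}$. By Borel–Cantelli, the block has $m_{\hat x}$-measure at least
$$N^{-2}e^{-(N-(1-\varepsilon)n)(h+\varepsilon)}$$
for all large $n$. Since $h>0$, this exceeds (4.2) when $\varepsilon$ is small.

Hence there is $v\in W(\hat x)\setminus A^NK$ such that the digits $e'_k$ of $\hat x+v$ agree with $e_k$ for $n<k\le N$. Take $v_n=\sum_{k\le n}A^{k-1}(e'_k-e_k)$. ∎

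We combine this with an observation on indices. Let $K'\subset K$ be a closed subgroup containing $AK'$ with finite index. Suppose that $W(\hat x)\subset K'$ are closed subgroups with $W(F\hat x)\cap AK'=AW(\hat x)$. Then $i_N(\hat x)=[K':W(\hat x)+A^NK']$ satisfies $i_N(F\hat x)=i_1(F\hat x)\,i_{N-1}(\hat x)$. By the ergodic theorem, almost surely
$$\text{either }W=K'\quad\text{or}\quad \tfrac1N\log i_N\to b\text{ for a constant }b>0.\tag{4.3}$$
Playing the size of an integer vector against its divisibility is an analogue of Garsia's separation argument [Gar62].

**Lemma 4.6.** *Either $V=K$ almost everywhere, or conclusion (i) of Proposition 4.1 holds.*

*Proof.* Suppose that $V=K$ fails on a set of positive measure.

*Step 1: an invariant rational line.* By (4.3), the lattice $\mathcal L_N(\hat x)$ of integer vectors lying in $V(\hat x)+A^NK$ has index $e^{bN+o(N)}$ in $\mathbb Z^2$. Fix $M$ with $Mb>3B$. For large $n$, any two vectors of $\mathcal L_{Mn}$ of norm at most $e^{B(n+1)}$ are parallel, because their determinant is smaller than the index.

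This applies to the vectors $v_n$ and $v_{n+1}$ of Lemma 4.5. So these vectors eventually span a fixed rational line $L(\hat x)$. As $Av_n\in\mathcal L_{Mn}(F\hat x)$, we have $L(F\hat x)=AL(\hat x)$. There are only countably many rational lines, so by recurrence $L(\hat x)$ is periodic under $A$, and hence fixed. By ergodicity it is a constant line $L$.

Let $v_0$ generate $L\cap\mathbb Z^2$, and let $K_L$ be the closure of $\mathbb Zv_0$ in $K$. Let $\pi$ be a linear form with kernel $L$ and $\pi(\mathbb Z^2)=\mathbb Z$. Then $\pi A=\lambda\pi$ for an integer $\lambda\ge1$, and $K/K_L=\varprojlim\mathbb Z/\lambda^N\mathbb Z$. In particular, $K_L\cap A^NK=A^NK_L$.

*Step 2: $m_{\hat x}$ is carried by $\hat x+K_L$.* This is trivial if $\lambda=1$, so suppose $\lambda>1$. Following Franks [Fra70], set $\tilde\theta=\lim\lambda^{-n}\pi\tilde f^n$. Then $\tilde\theta\tilde f=\lambda\tilde\theta$, and $\tilde\theta$ descends to a map $\theta:\mathbb T^2\to\mathbb R/\mathbb Z$. Let
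$$u_n=\pi\Big(\sum_{k\le n}A^{k-1}e_k\Big)=\lambda^n\tilde\theta(\tilde x_{-n})-\tilde\theta(\tilde x_0),\qquad N=Mn.$$

Consider the event that every vector of $\mathcal L_N$ of norm at most $e^{Bn}$ lies in $L$. It is $\mathcal E$-measurable and its probability tends to one. On this event, $u_n$ is determined by $x_0$, $\mathcal E$ and $e_{(n,N]}$. Therefore
$$
\begin{aligned}
Nh=H(e_{(0,N]}\mid x_0,\mathcal E)&\le H(e_{(n,N]}\mid\mathcal E)+o(n)+H(e_{(0,n]}\mid u_n,\mathcal E)\\
&\le (N-n)h+nh-H(u_n\mid\mathcal E)+o(n),
\end{aligned}
$$
where the second line uses Lemma 4.3. So $H(u_n\mid\mathcal E)=o(n)$.

Since $u_n$ determines $\theta(x_{-n})$ up to $O(\lambda^{-n})$, the factor $\theta$ has zero relative entropy. By Lemma 4.2, $\theta$ is constant on almost every leaf. So every $\theta(x_{-k})$ is $\mathcal E$-measurable, which proves the step.

*Step 3: $V$ contains $K_L$.* Let $W=V\cap K_L$. Then $W(F\hat x)\cap AK_L=AW(\hat x)$, and by Step 2 we may apply Lemma 4.5 to $W$ with any $M'\ge M$. The resulting vectors lie in $L$ by Step 1, and so they lie in $W+A^{M'n}K_L$.

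The quotient of $K_L$ by this group is generated by $v_0$, so its order is at most $e^{Bn}$. As $M'$ is arbitrary, (4.3) gives $W=K_L$. Since $V\ne K$, it follows that $\lambda>1$.

*Step 4: the curves are closed.* Let $\gamma\subset\mathbb R^2$ be the unstable curve of a typical point $[x,\omega]$. By Step 3 and Lemma 4.4(1), every translate $\gamma+jv_0$ is a leaf of $\mathcal F^u_\omega$. So $\gamma$ projects to an orbit of a Lipschitz vector field on the annulus $\mathbb R^2/\mathbb Zv_0$, or on its double cover if the cone family is not orientable there.

By Lemma 2.1, there are points $y_i$ tending to infinity in $\gamma$ and $n_i\in\mathbb Z^2$ with $y_i-n_i\to x$. As $\tilde\theta$ is constant on $\gamma$, we have $n_i\in\mathbb Zv_0$ for large $i$. So the orbit is recurrent in the annulus, and hence in its double cover. By the Poincaré–Bendixson theorem it is closed. Finally, $A$ has the integer eigenvalue $\lambda$. ∎

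## 5. Invariant laminations

We keep the notation of Section 4 and finish the proof of Proposition 4.1, assuming now that $V=K$ almost everywhere.

Let $\Lambda\subset\mathbb T^2$ be the support of $\mu$, and $\tilde\Lambda$ its lift to $\mathbb R^2$. By continuity, all backward orbits of a point of $\Lambda$ give the same unstable curve. These curves form a lamination of $\Lambda$ with Lipschitz tangent field. Extend this field to a Lipschitz line field on $\mathbb T^2$ transverse to $\mathcal F$, and let $\mathcal W$ be the resulting foliation.

We use the classical description of foliations of the torus [HeHi86]. If $\mathcal W$ has a closed leaf, then its closed leaves are parallel and no other leaf is recurrent. By Lemma 2.1, almost every unstable curve is then closed. Their common direction is fixed by $A$, so conclusion (i) holds.

Assume from now on that $\mathcal W$ has no closed leaf. It is then a suspension with irrational rotation number, and it has the following properties.

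- The recurrent leaves form the unique minimal set, which equals $\Lambda$ by Lemma 2.1. Its complement is a union of strips whose lifts project injectively to $\mathbb T^2$.
- Every finite index subgroup of $\mathbb Z^2$ acts minimally on the leaves of $\tilde\Lambda$.
- Lifted leaves are quasi-isometrically embedded, and stay at bounded distance from translates of an irrational line $\ker\pi^c$.
- There is a continuous function $\Phi^c:\tilde\Lambda\to\mathbb R$, constant on leaves, with $\Phi^c(x+n)=\Phi^c(x)+\pi^c(n)$. All but countably many of its level sets are single leaves.

The set $\tilde f(\tilde\Lambda)\subset\tilde\Lambda$ is a closed union of leaves invariant under $A\mathbb Z^2$, so it equals $\tilde\Lambda$. Thus $f^{-1}\Lambda=\Lambda$. Since $\tilde f-A$ is bounded, $A$ preserves $\ker\pi^c$. It follows that $A$ is either scalar or has distinct irrational eigenvalues. In both cases there is a second linear form $\pi^u$, independent of $\pi^c$, with
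$$\pi^cA=\lambda_c\pi^c,\qquad \pi^uA=\lambda_u\pi^u.$$
As $d\ge2$, we have $\lambda_c\neq1$ and $\bigcap_k(A^T)^k\mathbb Z^2=0$. The latter implies that the groups $A^{-k}\mathbb Z^2/\mathbb Z^2$ equidistribute in $\mathbb T^2$.

Unstable arcs grow exponentially and are quasi-isometrically embedded, so $\lambda_u>1$. Put $\Phi^u=\lim\lambda_u^{-n}\pi^u\tilde f^n$. For an arc $\gamma$ in a leaf of $\tilde\Lambda$ with endpoints $x$ and $y$,
$$1+\operatorname{length}(\tilde f^n\gamma)\asymp1+\lambda_u^n|\Phi^u(x)-\Phi^u(y)|.\tag{5.1}$$
Hence $\Phi^u$ maps each leaf homeomorphically onto $\mathbb R$.

The function $\Phi^c\tilde f-\lambda_c\Phi^c$ is periodic and constant on leaves, so it is constant. After adding a constant to $\Phi^c$, it vanishes. In the coordinates $(\pi^u,\pi^c)$, the pair $(\Phi^u,\Phi^c)$ now defines a semiconjugacy $\Phi:\Lambda\to\mathbb T^2$ from $f$ to $A$. It is one-to-one over a set of full area.

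For hyperbolic linearisations, rigidity of the centre exponent in the presence of an invariant unstable bundle was proved in [AGGS23, GX23]. We need the following version.

**Lemma 5.1.** *Uniformly on $\Lambda$, we have $\frac1n\log J_n\to\chi^c$.*

*Proof.* Regard $\psi^c$ as a Lipschitz function on $\Lambda$. Let $m$ be the unique measure on $\Lambda$ which $\Phi$ sends to area, and let $\chi=\int\psi^c\,dm$. A sequence of measures on $\Lambda$ converges to $m$ whenever its image under $\Phi$ converges to area. So the average $\bar\psi_k(x)$ of $\psi^c$ over $f^{-k}(x)$ tends to $\chi$ uniformly.

Let $x$ and $y$ lie on one leaf of $\tilde\Lambda$, and choose their backward orbits using the same $\omega\in K$. Set
$$\beta(x,y)=\sum_{k\ge1}\big(\psi^c(y_{-k})-\psi^c(x_{-k})\big).$$
If $\gamma_j$ are other leaves of $\tilde\Lambda$ converging to this one, then
$$\operatorname{dist}(y,\gamma_j)/\operatorname{dist}(x,\gamma_j)\to e^{\beta(x,y)}.$$
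To see this, apply the $n$-th inverse branch. The derivative of $f$ normal to the leaves is $e^{\psi^c}$. Between $x_{-n}$ and $y_{-n}$, the corresponding ratio is $1+O(e^{-cn})$ by Gronwall's inequality.

Thus $\beta$ does not depend on $\omega$. Averaging over $\omega$ gives
$$\beta(x,y)=\sum_{k\ge1}\big(\bar\psi_k(y)-\bar\psi_k(x)\big).$$

Now suppose $|\Phi^u(x)-\Phi^u(y)|\le1$, and compute $\beta(\tilde f^nx,\tilde f^ny)$ in both ways. The first formula with $\omega=0$ gives $S_n\psi^c(y)-S_n\psi^c(x)+O(1)$. In the second formula, the terms with $k\le n$ sum to $o(n)$, and the rest sum to $O(1)$ by (5.1). So $S_n\psi^c$ varies by $o(n)$ on each arc of $\Phi^u$-length one.

Irrational lines equidistribute. Hence the average of $S_n\psi^c$ over such an arc, with respect to $d\Phi^u$, is $n\chi+o(n)$. Therefore $\frac1nS_n\psi^c\to\chi$ uniformly, and $\chi=\chi^c$. ∎

**Lemma 5.2.** *We have $\Lambda=\mathbb T^2$ and $\chi^c=\log\lambda_c>0$. The map $f$ is expanding, $\Phi$ is a conjugacy, and the eigenvalues of $A$ are irrational.*

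*Proof.* Suppose that $\gamma$ is an arc in the boundary of a complementary strip $S\subset\mathbb R^2$. Fix a small $\varepsilon>0$. The arcs of $\mathcal F_n$ of length $s=e^{-(\chi^c+2\varepsilon)n}$ issuing from $\gamma$ cover a part of $S$ of area at least $cs$.

As $\chi^c\ge0$, Lemma 5.1 allows us to apply Lemma 2.3 to these arcs. So $|\det Df^n|\ge C^{-1}e^{(\chi^c-\varepsilon)n}\min\|Df^n\|$ on them. The area of $\tilde f^n(S)$ then tends to infinity. This is impossible, because $\tilde f^n(S)$ is a complementary strip and projects injectively to $\mathbb T^2$. Thus $\Lambda=\mathbb T^2$, and $\Phi$ is a homeomorphism.

Integrating (5.1) over the Lipschitz foliation $\mathcal W$ gives $\int\|Df^n\|\asymp\lambda_u^n$. Hence
$$(\lambda_u\lambda_c)^n=\int_{\mathbb T^2}|\det Df^n|=\lambda_u^ne^{n\chi^c+o(n)},$$
so $\chi^c=\log\lambda_c$. Since $\lambda_c\ne1$, this is positive, and $f$ is expanding by Lemma 5.1. Finally, (2.1) gives $\lambda_c\le\lambda_u^{1-\kappa}$, so $A$ is not scalar. ∎

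To identify $\mu$, we use a special case of [JR21, Theorem 1.1].

**Theorem 5.3** (Jordan and Rapaport). *Let $\lambda>1$, and let $(t_b)$ be real numbers indexed by a finite alphabet. Suppose there is $c>0$ such that, for all $n$, the sums $\sum_{k\le n}\lambda^{-k}t_{b_k}$ for distinct words are at least $c^n$ apart. If $(b_k)$ is an ergodic stationary process of entropy $h_0$, then the law of $\sum_{k\ge1}\lambda^{-k}t_{b_k}$ has exact dimension $\min(1,h_0/\log\lambda)$.*

**Lemma 5.4.** *The measure $\mu$ is absolutely continuous.*

*Proof.* Take as alphabet a complete set of residues of $\mathbb Z^2$ modulo $A\mathbb Z^2$. The map $(b_k)\mapsto z=\sum A^{-k}b_k$, taken modulo $\mathbb Z^2$, is a boundedly finite-to-one factor map from the full shift onto $(\mathbb T^2,A)$. Lift $\Phi_*\mu$ to an ergodic process. Its entropy $h_0$ is the entropy of $\mu$.

The slope of $\ker\pi^c$ is a quadratic irrational, so $|\pi^c(v)|\ge c/|v|$ for non-zero $v\in\mathbb Z^2$. Theorem 5.3 therefore applies with $\lambda=\lambda_c$ and $t_b=\pi^c(b)$.

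Let $Q_n$ be the partition of the plane into strips of $\pi^c$-width $\lambda_c^{-n}$. Let $R_n$ subdivide these into rectangles of $\pi^u$-length $\lambda_u^{-n}$. The first $n$ digits determine $R_n(z)$ up to boundedly many choices, so
$$H(R_n(z))\le nh_0+o(n).$$
Theorem 5.3 gives
$$H(Q_n(z))\ge n\min(\log\lambda_c,h_0)-o(n).$$

Now write $\mu$ as an average of standard pairs on leaves, lifted to a bounded region of the plane. Then $z$ differs from the image under $\Phi$ of a point $x$ of the pair by one of boundedly many integer vectors. The pair and this vector determine $Q_n(z)$. By (5.1), knowing $R_n(z)$ as well confines $x$ to an arc of length at most $C/\|D_xf^n\|$. Thus
$$H(R_n(z)\mid Q_n(z))\ge n\chi^u-C.$$

Together these give $h_0\ge\chi^u+\min(\log\lambda_c,h_0)$. As $\chi^u>0$, it follows that
$$h_0\ge\chi^u+\log\lambda_c=\int\log|\det Df|\,d\mu .$$
For a $C^2$ expanding map, the only invariant measure satisfying this inequality is the absolutely continuous one [Wal78]. ∎

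This completes the proof of Proposition 4.1.

*Proof of Theorem C.* Apply Proposition 3.2 if $\mu$ is not laminar, and Proposition 4.1 if it is. ∎

## 6. Neutral centre

A measure with zero centre exponent has neither stable manifolds nor two-dimensional unstable manifolds at its disposal. In this section we find a substitute.

Let $Y$ be a $u$-set and $Z=p(Y)$. We assume throughout that *every ergodic measure in $\mathcal G(Y)$ has $\chi^c=0$ and is not laminar*.

Let $\eta_r$ be the uniform probability density on the disc of radius $r$. A *$\delta$-segment* is normalised length on an arc with the following properties: its length lies in $[\delta,2\delta]$, it meets the $\delta$-neighbourhood of $Z$, and its translates by at most $\delta^2$ are admissible.

**Proposition 6.1.** *If $\delta$ is small, every $\delta$-segment $\sigma$ has the following properties.*

1. *For every Lipschitz function $\varphi$ with $|\varphi|\le1$,*
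$$\limsup_{k\to\infty}|(\sigma*\eta_{\delta^2}-\sigma)(\varphi\circ f^k)|\le\tfrac1{10}.$$
2. *The set of $x$ with $\operatorname{dist}(f^kx,Z)\to0$ has $\sigma$-measure at least $\frac12$.*

The idea is that crossings of unstable curves smooth out a measure at an exponential rate, while the centre direction changes scales only subexponentially. The $L^2$ estimate that expresses this is modelled on [Tsu05]. Here the required transversality comes from a gap in entropy, so no perturbation is needed.

**Lemma 6.2.** *There are $a>0$ and finitely many positive Lipschitz functions $q_i$ on $P$ such that $\sum_{f_Pw=w'}q_i(w)=1$ for all $w'\in P$, and such that each $\mu\in\mathcal G(Y)$ satisfies $\int(\psi^u+\log q_i)\,d\mu>2a$ for some $i$.*

*Proof.* Let $\mu\in\mathcal G(Y)$ be ergodic. By Proposition 3.2 it has a density $\rho$. The conditional probability of a preimage $y$ is $\rho(y)/(\rho(fy)|\det D_yf|)$. An integrable coboundary has integral zero, so
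$$H(x_{-1}\mid x_0)=\int\log|\det Df|\,d\mu=\chi^u.$$

Write $s_0=E^u(\hat x)$. If $H(x_{-1}\mid x_0,s_0)$ also equalled $\chi^u$, then invariance would give $H(x_{-n}\mid x_0,s_0)=H(x_{-n}\mid x_0)$ for all $n$. Given $x_0$, the line $s_0$ would then be independent of the backward orbit which determines it. It would be a function of $x_0$, contrary to Proposition 3.2. Hence
$$H(x_{-1}\mid x_0,s_0)<\int\psi^u\,d\mu.$$
Ergodic components are determined by $x_0$, so this holds for every $\mu\in\mathcal G(Y)$.

The left side is $-\int\log q\,d\mu$, where $q(w)$ is the conditional probability of $w$ given $f_Pw$. Replace $q$ by $(1-\varepsilon)q+\varepsilon/d$, approximate it in $L^1$ on all $d$ branches by a Lipschitz function, and normalise. This gives a function as in the statement with $\int(\psi^u+\log q)\,d\mu>0$. The inequality is open in $\mu$, and $\mathcal G(Y)$ is compact. ∎

Say that $w\in P$ is *$m$-good* if
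$$S_m(\psi^u+\log q_i)(w)\ge am\ \text{ for some }i,\qquad |S_m\psi^c(w)|\le am/10.$$
We allow a bounded additive error in both inequalities. By Lemma 2.2, on a standard pair in a leaf of $Y$, the points which are not $m$-good have measure at most $Ce^{-cm}$.

We now choose a sequence of times. Fix $L\ge a$ such that, for large $m$, the first two derivatives of $f_P^m$ and of its inverse branches are bounded by $e^{Lm/10}$. Put
$$m_2=\Big\lfloor\frac{\kappa|\log\delta|}{100L}\Big\rfloor,\qquad m_1=\Big\lfloor\frac{am_2}{20L}\Big\rfloor.$$
Choose $t_0\asymp|\log\delta|$ so that $f^{t_0}$ expands $\mathcal C$ by at least $1/\delta$. Choose an integer $N$, independent of $\delta$, with $e^{-aNm_1/2}\le\delta^8$. Set
$$t_j=t_0+jm_1\quad(j\le N),\qquad n=t_{N+1}=t_N+m_2.$$
Then $n=O(|\log\delta|)$. In what follows, constants and powers of $n$ are absorbed into $\delta^c$.

Fix a $\delta$-segment $\sigma$, and write $\sigma_v$ for its translate by $v$, where $|v|\le\delta^2$. Let $\sigma_Y$ be normalised length on a nearby unstable arc coming from $Y$. We take its length to be a large constant multiple of $\delta$. Then every $\mathcal F_k$ defines an injective holonomy from the arc of $\sigma_v$ into that of $\sigma_Y$, along arcs of length $O(\delta)$.

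Let $G$ be the set of points $x$, on any of these arcs, such that
$$J_k(x)\le\delta^{\kappa/2-1}\ \ (k\le n),\qquad f^{t_j}x\text{ is }(t_{j+1}-t_j)\text{-good}\ \ (j\le N).\tag{6.1}$$

**Lemma 6.3.** *The set $G$ has measure at least $1-\delta^c$ for $\sigma_Y$ and for every $\sigma_v$.*

*Proof.* Until the arc of $\sigma_Y$ reaches length one, (2.1) gives $J_k\le C\delta^{\kappa-1}$. After that, Lemma 2.2 applies. Gaining a further factor $\delta^{-\kappa/3}$ by time $n$ requires a definite positive average of $\psi^c$ over at least $c|\log\delta|$ steps. So, outside a set of $\sigma_Y$-measure $\delta^c$, we have $J_k\le C\delta^{2\kappa/3-1}$ for all $k\le n$. The second condition of (6.1) also follows from Lemma 2.2.

Now consider the points of $\sigma_v$ for which the first condition fails for the first time at $k$. Lemma 2.3 applies to them, with the foliation $\mathcal F_k$ and $\varrho=C\delta^{\kappa/2}$. The holonomy sends them into the exceptional set above, with derivative comparable to one. So they have measure at most $\delta^c$, and we may sum over $k\le n$.

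At the remaining points, Lemma 2.3 applies with $\mathcal F_n$. It transfers the second condition from $\sigma_Y$ in the same way. ∎

The next lemma deals with curves which cross at a definite angle. For small $\theta>0$, let $\zeta_\theta(x,x')$ be a $2/\theta$-Lipschitz function of the angle between the tangent lines at $x$ and $x'$. We take it to be $0$ for angles below $\theta/2$ and $1$ for angles above $\theta$.

**Lemma 6.4.** *If $\ell$ and $\ell'$ are standard pairs, the image of $\zeta_\theta\cdot(\ell\times\ell')$ under $(x,x')\mapsto x-x'$ has a density bounded by $C\theta^{-5}$. If both pairs are first multiplied by $\theta^{-1}$-Lipschitz cut-offs vanishing at their endpoints, this density is also $C\theta^{-5}$-Lipschitz.*

*Proof.* In arc length parameters, the difference map is bounded in $C^2$ and has Jacobian at least $c\theta$ on the support of $\zeta_\theta$. Cover this support by $O(\theta^{-2})$ squares of side $c\theta$, on each of which the map has a $C\theta^{-1}$-Lipschitz inverse. Take a subordinate $C\theta^{-1}$-Lipschitz partition of unity. Each square contributes a density bounded by $C\theta^{-1}$, which in the second case is $C\theta^{-3}$-Lipschitz. ∎

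Set $r_1=\delta^{\kappa/4}$ and $r_2=\delta^4$. We show that at time $n$ our measures look the same at these two scales.

**Lemma 6.5.** *If $\nu$ is $f^n_*\sigma_v$ or $f^n_*\sigma_Y$, then $\|\nu*\eta_{r_1}-\nu*\eta_{r_2}\|_{L^1}\le\delta^c$.*

*Proof.* Choose nested partitions of the arc such that the pieces of the $j$-th partition become standard pairs at time $t_j$. Keep only the pieces which meet $G$, and let $\nu_j$ be the image of the remaining measure under $f^{t_j}$. We regard $\nu_j$ also as a measure on $P$. Define
$$E_j(r)=r^{-2}(\nu_j\times\nu_j)\{|x-x'|\le r\}.$$
Define $T_j(r,\theta)$ in the same way, counting only pairs whose angle is at most $\theta$. Cauchy–Schwarz on a grid gives $E_j(r')\le CE_j(r)$ for $r'\ge r$. Lemma 6.4 gives
$$E_j(r)\le T_j(r,\theta)+C\theta^{-5}.\tag{6.2}$$

Let $m=t_{j+1}-t_j$ and $\theta=e^{-Lm}$. For $r_2\le r\le2r_1$, which implies $r\le\theta^2$, we claim that
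$$T_{j+1}(r,\theta)\le e^{-am/2}E_j(r).\tag{6.3}$$

Cover $\mathbb{RP}^1$ by arcs $I$ of length $2\theta$ with bounded overlap, so that any two directions within $\theta$ of each other lie in a common arc. Then
$$T_{j+1}(r,\theta)\le Cr^{-4}\int\sum_I\nu_{j+1}(B(z,r)\times I)^2\,dz.$$
For $y\in f^{-m}(z)$, let $B_y$ be the corresponding preimage of $B(z,r)$. Let $b_y(I)$ be the part of $\nu_{j+1}(B(z,r)\times I)$ which comes from $B_y$, and write $U(y)=\|D_yf^m\|$.

Let $s_I$ be the centre of $I$. If $b_y(I)>0$, the preimage of $(z,s_I)$ over $y$ closely follows a good orbit for $m$ steps, by the choice of $L$. So it is good. For each $i$, the weights $e^{S_m\log q_i}$ sum to one over the preimages of $(z,s_I)$. Hence
$$\sum_{y:\,b_y(I)>0}U(y)^{-1}\le Ce^{-am}.$$
By Cauchy–Schwarz,
$$\sum_I\Big(\sum_yb_y(I)\Big)^2\le Ce^{-am}\sum_y{}'\,U(y)\,\nu_j(B_y)^2,$$
where the last sum is over those $y$ with $|\log J_m(y)|\le am/10+C$.

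For such $y$ we have $B_y\subset B(y,\rho)$, where $\rho=Cre^{am/10}$. Consider a component of a standard arc in $B(y,2\rho)$ which meets $B_y$. It has length at least $\rho$. Its image under $f^m$ is short and has bounded curvature, so it meets $B_y$ in length at most $Cr/U(y)$. Thus
$$\nu_j(B_y)\le\frac{Cr}{\rho\,U(y)}\,\nu_j(B(y,2\rho)).$$
Substitute this, and change variables from $z$ to $y$ using $|\det Df^m|\asymp UJ_m$. We obtain
$$T_{j+1}(r,\theta)\le\frac{Ce^{-9am/10}}{r^2\rho^2}\int\nu_j(B(y,2\rho))^2\,dy\le Ce^{-7am/10}E_j(4\rho),$$
which proves (6.3).

Start from $E_0(r)\le\delta^{-8}$, and apply (6.2) and (6.3) to the first $N$ blocks. This gives $E_N(r)\le Ce^{5Lm_1}\le Ce^{am_2/4}$. With $\theta=e^{-Lm_2}$, the last block then gives
$$T_{N+1}(r,\theta)\le Ce^{-am_2/4}\le\delta^c.$$

Apply the cut-offs of Lemma 6.4 to the pairs in $\nu_{N+1}$, and call the result $\nu'$. By Lemma 6.3, $\nu-\nu'$ has mass at most $\delta^c$. Let $g=(\eta_{r_1}-\eta_{r_2})*(\eta_{r_1}-\eta_{r_2})$, so that
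$$\|\nu'*(\eta_{r_1}-\eta_{r_2})\|_{L^2}^2=\iint g(x-x')\,d\nu'\,d\nu'.$$
Split this integral using $\zeta_\theta$. The part with weight $1-\zeta_\theta$ is at most $CT_{N+1}(2r_1,\theta)+CT_{N+1}(2r_2,\theta)$. The function $g$ has integral zero, bounded $L^1$ norm and support in $B(0,2r_1)$. So by Lemma 6.4, the part with weight $\zeta_\theta$ is at most $C\theta^{-5}r_1$. Both parts are at most $\delta^c$. ∎

*Proof of Proposition 6.1.* Write $\nu_v=f^n_*\sigma_v$ and $\nu_Y=f^n_*\sigma_Y$.

We first show that $\nu_v$ is much closer to $Z$ than $\sigma_v$ is. By Lemma 2.3, the $\mathcal F_n$-holonomy sends $\sigma_v|_G$ to a measure bounded by $C\sigma_Y$, and corresponding orbits stay $C\delta^{\kappa/2}$-close up to time $n$. Hence
$$\nu_v*\eta_{r_1}\le C\,\nu_Y*\eta_{r_1}$$
up to an error of $L^1$ norm $\delta^c$. By Lemma 6.5, the same holds with $r_2$ in place of $r_1$. So all but $\delta^c$ of the mass of $\nu_v$ lies within $2\delta^4$ of $Z$. Cutting the curve into short arcs, we conclude that
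$$\nu_v\text{ is within }\delta^c\text{ in total variation of a convex combination of }\delta^2\text{-segments.}\tag{6.4}$$

In particular, with probability $1-\delta^c$, an orbit stays $C\delta^{\kappa/2}$-close to $Z$ until time $n$ and then lands in a $\delta^2$-segment. Repeating this with $\delta^2,\delta^4,\dots$ proves (2).

Next we compare $\sigma$ with $\sigma_v$. Their $\mathcal F_n$-holonomy is defined except within $C\delta^2$ of the endpoints. On $G$, it has derivative $1+O(\delta^c)$ and keeps orbits $C\delta^{\kappa/2}$-close up to time $n$. So $\|(\nu_v-\nu_0)*\eta_{r_1}\|_{L^1}\le\delta^c$, and Lemma 6.5 gives
$$\|(\nu_v-\nu_0)*\eta_{\delta^4}\|_{L^1}\le\delta^c.\tag{6.5}$$

Let $\Delta(\delta,k)$ be the supremum of $|(\sigma*\eta_{\delta^2}-\sigma)(\varphi\circ f^k)|$ over all $\delta$-segments. The measure $\sigma*\eta_{\delta^2}$ is an average of the measures $\sigma_v$. So for $k\le n$, the holonomy gives
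$$\Delta(\delta,k)\le\delta^c+C\operatorname{Lip}(\varphi)\,\delta^{\kappa/2}.$$
For $k>n$, (6.4) and (6.5) give
$$\Delta(\delta,k)\le\delta^c+2\Delta(\delta^2,k-n).$$
The number of times the second inequality can be applied tends to infinity with $k$. Therefore
$$\limsup_{k\to\infty}\Delta(\delta,k)\le\sum_{j\ge0}2^j\delta^{c2^j},$$
which proves (1). ∎

## 7. Finiteness and uniqueness

We can now prove Theorems A and B. Under the hypothesis of either theorem, conclusion (i) of Proposition 4.1 is impossible. So every ergodic $u$-Gibbs measure with $\chi^c\ge0$ is absolutely continuous, and none with $\chi^c=0$ is laminar.

For non-zero exponents, we use the following standard facts, which go back to [BV00] and [ABV00].

**Lemma 7.1.** *Let $\mu$ be an ergodic $u$-Gibbs measure.*

1. *Suppose $\chi^c<0$, and let $\gamma$ be an unstable arc centred at a $\mu$-typical point. There is $c>0$ such that every admissible arc sufficiently $C^1$-close to $\gamma$ meets the basin of $\mu$ in length at least $c$.*
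2. *Suppose $\chi^c>0$ and $\mu$ is absolutely continuous. Then almost every point of some open disc of positive $\mu$-measure lies in the basin of $\mu$.*

*Proof.* In the first case, a subset of $\gamma$ of positive length lies in the basin and has Pesin stable manifolds of uniform size. These are transverse to $\mathcal C$, and their holonomy is absolutely continuous with bounded Jacobian [QXZ09]. This gives (1).

In the second case, Pesin theory gives a disc $U$ and a set $\Omega\subset p^{-1}U$ of positive measure with the following property. The inverse branches along orbits in $\Omega$ contract $U$ at a uniform exponential rate, and so have bounded distortion. At time $n$, the distinct images of $U$ are disjoint and have total measure at least $\mu(\Omega)$.

Take a compact subset $E$ of the basin with $\mu(E)>1-\mu(\Omega)/2$. By absolute continuity, the images which meet $E$ have total area bounded below. Their area outside $E$ tends to zero. So the density of $E$ in some of them tends to one, and bounded distortion gives (2). ∎

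Every $u$-set contains a minimal one, and every $u$-Gibbs measure on a minimal $u$-set has full support in it.

**Proposition 7.2.** *For each minimal $u$-set $Y$, there are an ergodic measure $\mu_Y\in\mathcal G(Y)$ and an open set $U_Y\subset X$ meeting $Y$ which no other ergodic $u$-Gibbs measure charges.*

*Proof.* Suppose first that $Y$ carries an ergodic $u$-Gibbs measure $\mu_Y$ with $\chi^c<0$. Let $U_Y$ be a small neighbourhood of a typical point. If $\mu$ charges $U_Y$, then almost every point of some unstable arc centred in $U_Y$ lies in the basin of $\mu$. By Lemma 7.1(1), the two basins meet, so $\mu=\mu_Y$.

Suppose next that $Y$ carries such a measure $\mu_Y$ with $\chi^c>0$. Let $U_Y=p^{-1}U$, where $U$ is the disc of Lemma 7.1(2). A measure $\mu$ charging $U$ is absolutely continuous or has negative centre exponent. In either case its basin meets $U$ in positive area; in the second case we use Lemma 7.1(1) and Fubini's theorem. Again $\mu=\mu_Y$.

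In the remaining case, $Y$ satisfies the assumption of Section 6. Let $\mu_Y$ be any ergodic measure in $\mathcal G(Y)$, and fix a small $\delta$. Choose $U_Y$ so small that the unstable arcs of length $\delta$ centred in it give $\delta$-segments, any two of which satisfy $\|(\sigma-\sigma')*\eta_{\delta^2}\|_{L^1}\le\frac1{10}$.

If $\mu$ charges $U_Y$, choose $\sigma$ and $\sigma'$ carried by the basins of $\mu$ and $\mu_Y$. Proposition 6.1(1) gives $|\mu(\varphi)-\mu_Y(\varphi)|\le\frac3{10}$ for every Lipschitz $\varphi$ with $|\varphi|\le1$. The two ergodic measures are not mutually singular, so they are equal. ∎

*Proof of Theorem B.* The support of an ergodic $u$-Gibbs measure contains a minimal $u$-set $Y$, so the measure is $\mu_Y$.

Suppose there were infinitely many minimal $u$-sets. A sequence of distinct ones would converge in the Hausdorff metric to a $u$-set, containing some minimal $Y$. Infinitely many of them would then meet $U_Y$, contrary to Proposition 7.2. So there are finitely many ergodic $u$-Gibbs measures $\mu_1,\dots,\mu_s$, and their supports $Y_i\subset X$ are disjoint. Each is physical, by absolute continuity or by Lemma 7.1(1).

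Two points in one fibre of $p$ are forward asymptotic under $F$. Hence the sets $Z_i=p(Y_i)$ are also disjoint.

Let $R$ be the complement of the union of the basins, so that $f^{-1}R=R$. Suppose that $R$ has positive area. Almost every orbit in $R$ avoids the discs of Lemma 7.1(2). By Fubini's theorem and Lemma 2.2, there are an admissible segment $\gamma$ and a density point $x$ of $R\cap\gamma$ whose orbit avoids these discs and has only $u$-Gibbs limit measures.

Lift $x$ to a point $\hat x\in X$. Its forward orbit accumulates on all of $Y_i$ for some $i$ with $\chi^c(\mu_i)\le0$. Consider arcs of $f^n\gamma$ of a fixed length centred at $f^nx$. By bounded distortion, the density of $R$ in these arcs tends to one. Their $C^1$ distance from the unstable arcs at $F^n\hat x$ tends to zero.

If $\chi^c(\mu_i)<0$, this contradicts Lemma 7.1(1). If $\chi^c(\mu_i)=0$, then Proposition 6.1(2) applies to $Y_i$. For infinitely many $n$, at least half of the arc of length $\delta$ has orbits converging to $Z_i$. Almost all such points lie in the basin of $\mu_i$, by Lemma 2.2 and the disjointness of the $Z_j$. This is again a contradiction. ∎

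It remains to count the measures when the linearisation is irrational.

*Proof of Theorem A.* The preceding proof applies here as well. Suppose that there are two ergodic $u$-Gibbs measures. Their supports $Z_1$ and $Z_2$ are disjoint, so we may enclose them in disjoint compact subsurfaces $N_1,N_2\subset\mathbb T^2$.

Each unstable curve coming from $Y_i$ lifts to an unbounded curve in a component of the preimage of $N_i$. This component therefore has a non-trivial stabiliser in $\mathbb Z^2$. Loops in $N_1$ and $N_2$ are disjoint, so their homology classes are proportional. Hence all these stabilisers lie in a single rational line $L$.

It follows that such a lifted curve $\gamma$ and its image $\tilde f(\gamma)$ are both unbounded and lie at a bounded distance from $L$. Since $\tilde f-A$ is bounded, $AL=L$. This contradicts the irrationality of $A$.

Thus there is exactly one $u$-Gibbs measure. By Lemma 2.2, its basin has full length in every $C^2$ curve tangent to $\mathcal C$. By Fubini's theorem, it has full area. ∎
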